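\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bir}{\dashrightarrow}
\newcommand{\hvol}{\widehat{\vol}}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{claim}[subsection]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}

\title{On termination of log flips without pseudo-effectivity or bigness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, in every dimension $n$, that log flips of a klt pair terminate if a suitable auxiliary pair has Kodaira dimension at least $n-2$. The given pair need not be pseudo-effective: for instance, it is enough that its boundary or its anticanonical divisor has Iitaka dimension at least $n-1$.
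\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\C$. Notation is fixed in section 2, and other fields are discussed in section 4.

Let $(X/Z,B)$ be a klt pair and let $B^1,\dots,B^p$ be the components of $B$. For a Weil $\Q$-divisor $D$ on $X$, let $\kappa(D/Z)$ be $\dim Z$ plus the Iitaka dimension of $D$ on the generic fibre of $X\to Z$. When $B$ is rational, put $\kappa(X/Z,B)=\kappa((K_X+B)/Z)$. If this is not $-\infty$, let $\alpha(X/Z,B)\ge 0$ be the dimension of the Albanese image of a smooth model of the geometric generic fibre of the Iitaka fibration of $K_X+B$ over $Z$. As in \cite{B}, $\lambda(X/Z,B)$ is the dimension of the log canonical model if $(X/Z,B)$ has a good log minimal model, and is $-\infty$ otherwise. Finally, call a $\Q$-divisor $M\ge 0$ on $X$ \emph{admissible} if
$$
M\sim_\Q a_0K_X+a_1B^1+\dots+a_pB^p\ /Z
$$
for some rational numbers $a_j$ of arbitrary signs.

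Birkar \cite{B} proved that log flips terminate when $\dim X=4$ and $\lambda(X/Z,B)\ge 2$. In dimension four, termination has since been proved for pseudo-effective pairs \cite{M}\cite{CT} and then for all projective lc pairs with rational boundary \cite{O}. For fivefolds see \cite{Tr}, which also reports on work of J.~Liu. In arbitrary dimension, Hashizume \cite{H}, building on Han--Qi--Zhuang \cite{HQZ}, proved termination for projective klt pairs such that $K_X+B$ or $B$ is big. In the next theorem nothing has to be big, and the Kodaira dimension is that of an auxiliary pair, for which the flips need not be negative.

\begin{thm}\label{t-main}
Let $(X/Z,B)$ be a klt pair of dimension $n$. Assume that there are a klt pair $(W/Z,\Gamma)$ with rational boundary and a birational morphism $\pi\colon W\to X/Z$ such that
\begin{enumerate}
\item[(i)] $\Supp\pi_*\Gamma$ is contained in the support of an admissible divisor, and
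\item[(ii)] $\kappa(W/Z,\Gamma)\ge n-2$, or more generally $\kappa(W/Z,\Gamma)+\alpha(W/Z,\Gamma)\ge n-2$.
\end{enumerate}
Then there is no infinite sequence of log flips$/Z$ starting with $(X/Z,B)$.
\end{thm}

\begin{cor}\label{c-main}
Let $(X/Z,B)$ be a klt pair of dimension $n$, and let $D$ be any rational linear combination of $K_X,B^1,\dots,B^p$. Log flips$/Z$ starting with $(X/Z,B)$ terminate in each of the following cases:
\begin{enumerate}
\item $\lambda(X/Z,B')\ge n-2$ for some klt pair $(X/Z,B')$ with $\Supp B'\subseteq\Supp B$;
\item $\kappa(D/Z)\ge n-1$;
\item $\kappa(D/Z)=n-2$, and the general fibre of the Iitaka fibration of $D$ over $Z$ is not uniruled.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Take a log resolution $W\to X$ with a morphism $\psi$ to the log canonical model $S$ of $(X/Z,B')$. Let $\Gamma$ be a rational klt boundary obtained by slightly increasing the coefficients of the positive part of the crepant pullback of $B'$. For a small ample $\Q$-divisor $H$ on $S$, the $\Q$-divisor $K_W+\Gamma-\psi^*H$ is $\R$-linearly, hence $\Q$-linearly, equivalent to an effective divisor on the generic fibre over $Z$. So $\kappa(W/Z,\Gamma)\ge\dim S\ge n-2$. Condition (i) holds because $\sum B^j$ is admissible.

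(2), (3) Resolving the map given by a suitable multiple $mD$, we get a resolution $\pi\colon W\to X$, a surjective morphism $f\colon W\to S/Z$ with $\dim S=\kappa(D/Z)$, a very ample $H$ on $S$, and $R\ge 0$ with $\pi_*f^*H+R\sim mD/Z$. The components of a general fibre of $f$ either have non-negative Kodaira dimension or are rational curves.

In the first case $K_W+lf^*H$ is $\Q$-linearly equivalent to an effective divisor for $l\gg 0$. A general $\Gamma\sim_\Q(l+1)f^*H$ has $\kappa(W/Z,\Gamma)\ge\dim S$, and $\pi_*\Gamma+(l+1)R$ is admissible. In the second case $-K_W+lf^*H\sim_\Q A+E$ for $l\gg0$, with $A$ ample and $E\ge 0$. For an integer $t\gg 0$, a general $\Gamma\sim_\Q tA$ has $\kappa(W/Z,\Gamma)=n$, and $\pi_*(\Gamma+tE)+tlR$ is admissible.
\end{proof}

The theorem of \cite{B} is case (1) with $n=4$ and $B'=B$. None of the three cases forces $K_X+B$ to be pseudo-effective. In (2) and (3) one can take $D=-K_X$, and for rational $B$ also $D=B$ or $D=-(K_X+B)$.

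Theorem \ref{t-main} is deduced from a bound on singularities, which applies to more models than those reached by flips (see Definition \ref{d-below}).

\begin{thm}\label{t-vol}
Under the assumptions of Theorem \ref{t-main} there is $c>0$ such that $\hvol(y,Y)\ge c$ for every pair $(Y/Z,B_Y)$ below $(X/Z,B)$ and every closed point $y\in Y$. In particular, the Cartier indices of Weil divisors on these $Y$ are uniformly bounded.
\end{thm}

The idea of bounding local volumes along the LMMP is due to \cite{HQZ}, where it is done in the big case. The passage from bounded index to termination is Shokurov's argument \cite{Sh}, made unconditional by the semicontinuity theorem in Landi's recent preprint \cite{La}. Theorem \ref{t-vol} does not depend on \cite{La}. That the cone conjecture should bear on termination was suggested in the last section of \cite{B}. We use the cases of it proved in \cite{T} and \cite{PS}, together with translations by rational sections as in \cite{K}.

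\section{Preliminaries}

\begin{defn}\label{d-below}
In a pair $(X/Z,B)$, the morphism $X\to Z$ is a projective surjection of normal quasi-projective varieties and $B$ is an $\R$-boundary with $K_X+B$ $\R$-Cartier. Log discrepancies are written $a(P,X,B)$. A $\Q$-factorial klt pair $(Y/Z,B_Y)$ is \emph{below} $(X/Z,B)$ if there is a birational map $X\bir Y/Z$ whose inverse contracts no divisor, $B_Y$ is the pushforward of $B$, and $a(P,Y,B_Y)\ge a(P,X,B)$ for every prime divisor $P$ over $X$.
\end{defn}

Let $K$ be a finitely generated field over $\C$, of transcendence degree $n$. A \emph{divisor of $K$} is a prime divisor $P$ on some normal model of $K$, identified with $\ord_P$. Unless stated otherwise, a \emph{valuation} is a positive real multiple of some $\ord_P$, and log discrepancies are extended to valuations by homogeneity. Given a subfield $k$, we call $P$ \emph{horizontal} over $k$ if $\ord_P$ is trivial on $k$, and \emph{vertical} otherwise.

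A \emph{germ} in $K$ is a pair $(R,v)$, where $R\subset K$ is the local ring of a closed point of a normal model and $v$ is a valuation centred at that point. Its volume is
$$
\vol(R,v)=\limsup_{t\to\infty}\frac{n!}{t^n}\dim_\C R/\{h\in R\mid v(h)>t\}.
$$
For a closed point $y$ of a klt variety $Y$, the local volume $\hvol(y,Y)$ is the infimum of $a(v,Y,0)^n\vol(\mathcal O_{Y,y},v)$ over $v$ centred at $y$. By \cite{LX}, divisorial valuations suffice here.

\subsection{Results used}\label{s-results}
\begin{enumerate}
\item[(a)] The Cartier index at $y$ of a $\Q$-Cartier Weil divisor on a klt $n$-fold $Y$ is at most $n^n/\hvol(y,Y)$ \cite[Corollary 1.4]{XZ}.
\item[(b)] Fix $n$, $r$ and a finite set of coefficients. Consider the $n$-dimensional lc pairs with these coefficients such that $r$ times the canonical divisor and $r$ times each boundary component are Cartier. Their log discrepancies form a set with no accumulation point \cite[Theorem 1.2]{N}.
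\item[(c)] For a klt pair of dimension $n$, the function $x\mapsto\mld(x)$ on closed points is lower semicontinuous, hence at most $n$ \cite{La}. At a general closed point of a proper irreducible subvariety $T$, its value is $\mld(\eta_T)+\dim T$, where $\eta_T$ is the generic point \cite{A1}.
\item[(d)] A projective klt pair with rational boundary has a good log minimal model if it is fibred over a variety of maximal Albanese dimension and the general fibre has one \cite{BC}. If $(F,\Delta)$ is projective klt with $K_F+\Delta\sim_\Q0$, then its Albanese map is a contraction, and it becomes a product of pairs after a finite \'etale base change \cite[Theorem 0.1]{A2}.
\item[(e)] Let $(F,\Delta)$ be an abelian variety, or a projective klt pair of dimension $\le2$ with $K_F+\Delta\sim_\Q0$. Then $\Aut(F,\Delta)$ has a rational polyhedral fundamental domain on the effective nef cone \cite{PS}\cite{T}. It follows that its image in $\mathrm{GL}(N^1(F))$ is finitely generated \cite[Corollary 4.15]{Lo}.
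\end{enumerate}

\subsection{The norm of a valuation}
Choose a smooth projective model $V$ of $K$, and put $\|v\|=a(v,V,0)$ and $\|P\|=\|\ord_P\|\ge1$. The letter $C$ denotes positive constants, which may change from line to line. For a polynomial $p$ with coefficients in a subfield of $K$, let $\gamma_v(p)$ be the least value of $v$ on its coefficients.

\begin{lem}\label{l-norm}
The following hold with constants independent of $v$.
\begin{enumerate}
\item For a fixed divisor $G$ on $V$ and a fixed $\varphi\in K^*$, we have $|v(G)|\le C\|v\|$ and $|v(\varphi)|\le C\|v\|$.
\item If $(V,\Theta)$ is sub-klt on an open set $U$, then $C^{-1}\|v\|\le a(v,V,\Theta)\le C\|v\|$ for $v$ centred on $U$.
\item Changing $V$, or extending $v$ to a fixed finite extension of $K$, changes $\|v\|$ by a bounded factor.
\item Let $y_1,\dots,y_d\in K$ be algebraically independent over a subfield $k\supseteq\C$. For all $c\ge 1$ and all nonzero $p\in k[y]$ of degree $\le c$, we have $|v(p)-\gamma_v(p)|\le Cc\|v\|$.
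\end{enumerate}
\end{lem}

\begin{proof}
(1) holds because log canonical thresholds on $V$ are positive. In (2) the upper bound follows from (1), and the lower bound from the fact that $(U,(1+\epsilon)\Theta)$ is sub-klt for some $\epsilon>0$. For (3), let $V'\to V$ be a generically finite morphism of smooth projective models with ramification divisor $G$. Then $a(v,V,0)=a(v',V',0)+v'(G)$ for every extension $v'$ of $v$, and (1) applies.

In (4), the lower bound for $v(p)$ follows from (1). For the upper bound we may take $v=\ord_P$. At the generic point of $P$, the pullback of $\Omega^1_V$ has colength $\|P\|$ in the sheaf of forms with log poles along $P$, which contains every $d\varphi/\varphi$. Together with (1), this shows that a fixed $\C$-derivation $\partial$ of $K$ satisfies $v(\partial\varphi)\ge v(\varphi)-C\|v\|$ for all $\varphi$. Extend the $\partial/\partial y_j$ to $k$-derivations of $K$. By Taylor's formula the coefficient of $y^\mu$ in $p$ is $\sum_\nu(-y)^\nu\partial^{\mu+\nu}p/(\mu!\nu!)$, whose value is at least $v(p)-Cc\|v\|$.
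\end{proof}

\begin{defn}
Let $(R,v)$ be a germ. The \emph{size} of an effective $\R$-divisor $G$ on $\Spec R$ is
$$
s(G)=\inf\{v(h)/m\mid h\in K^*,\ m\ge1,\ \dv(h)\ge mG\ \text{on}\ \Spec R\}.
$$
Size is monotone, homogeneous and subadditive. It is at most $v(G)$ if $G$ is $\Q$-Cartier, and $G\le G'+\dv(h)$ implies $s(G)\le s(G')+v(h)$.

Now fix a sequence of germs $(R_i,v_i)$ in $K$. A set $\mathcal B$ of divisors of $K$ is \emph{negligible} if the sums
$$
\Xi_i(\mathcal B)=\sum_{P\in\mathcal B,\ P\ \text{on}\ \Spec R_i}\|P\|\,P
$$
are finite and have bounded size. A single divisor $P$ is negligible if $\{P\}$ is. A function $\varphi\in K$ is \emph{tame} if its polar divisors on the $\Spec R_i$ have bounded size. The sequence is \emph{controlled} if the $\|v_i\|$ are bounded and, for some smooth projective model $V$, the set of divisors not on $V$ is negligible. The latter then holds for every higher model too.
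\end{defn}

Subsets and finite unions of negligible sets are negligible. All these properties pass to subsequences.

\begin{lem}\label{l-tame}
Let $(R_i,v_i)$ be a controlled sequence, with $V$ as in the definition.
\begin{enumerate}
\item A function is tame if and only if each of its poles on $V$ is negligible.
\item The tame functions form a field which is algebraically closed in $K$. Each divisor that is vertical over this field is negligible.
\item Let $K'/K$ be finite. Extend $v_i$ to $v_i'$, and let $R_i'$ be the localisation at the centre of $v_i'$ of the normalisation of $R_i$ in $K'$. Then $(R_i',v_i')$ is controlled, tame functions remain tame, and the divisors lying over a negligible set form a negligible set. Moreover $\vol(R_i',v_i')\le[K':K]\vol(R_i,v_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A fixed pole of a tame function is clearly negligible. Conversely, let $\mathcal B$ consist of the poles of $\varphi$ on $V$ and all divisors not on $V$. By Lemma \ref{l-norm}(1), the polar divisor of $\varphi$ on $\Spec R_i$ is at most $C\,\Xi_i(\mathcal B)$.

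(2) By (1), the tame functions form a ring which is integrally closed in $K$. If $\varphi\neq0$ is tame, its divisor of zeros is its polar divisor plus $\dv(\varphi)$, and $v_i(\varphi)$ is bounded. So $1/\varphi$ is tame. A vertical divisor is a pole of some tame function.

(3) If $P'$ lies over $P$ with ramification index $e$, then $\|P'\|\le Ce\|P\|$ by Lemma \ref{l-norm}(3). Pulling back the inequalities that define size therefore gives the first assertions. Let $\tilde R_i$ be the normalisation. Choose a free $R_i$-submodule $\Lambda\subseteq\tilde R_i$ of rank $[K':K]$ and $0\ne b\in R_i$ with $b\tilde R_i\subseteq\Lambda$. The ring $R_i'/\{v_i'>t\}$ is a quotient of $\tilde R_i$, so it is represented by a subspace of $\tilde R_i$ whose nonzero elements have value $\le t$. Multiplication by $b$ embeds this subspace in $\Lambda/\{v_i>t+v_i(b)\}\Lambda$. This gives the inequality.
\end{proof}

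\section{Proof of the theorems}

\emph{Step 1.}
We first show that Theorem \ref{t-vol} implies Theorem \ref{t-main}, following \cite{Sh}. Let $X_i\bir X_{i+1}/Z_i$ be an infinite sequence of log flips$/Z$ starting with $(X/Z,B)$, with boundaries $B_i$. Let $E_i^-\subset X_i$ and $E_i^+\subset X_{i+1}$ be the preimages of the locus in $Z_i$ over which one of the two contractions is not an isomorphism. Log discrepancies never decrease, and they increase strictly for divisors centred in $E_i^-$, or equivalently in $E_i^+$ \cite[Lemma 3.38]{KM}. Small $\Q$-factorialisations \cite{BCHM} of the $(X_i/Z,B_i)$ are therefore below $(X/Z,B)$. By Theorem \ref{t-vol} and \ref{s-results}(b), the log discrepancies of all the $(X_i,B_i)$ form a set with no accumulation point.

Let $a_i$ be the least log discrepancy of $(X_i,B_i)$ at a divisor centred in $E_i^-$. By \ref{s-results}(c) we have $a_i\le n$, so the $a_i$ take finitely many values. After dropping finitely many flips, there are $a,d,b$ with the following properties: $a_i\ge a$ for all $i$, and for infinitely many $i$ there is an irreducible closed $T_i\subseteq E_i^-$ of dimension $d$, with $\mld(\eta_{T_i})=a$, whose image in $Z$ has dimension $b$.

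Let $L_i\subseteq X_i$ be the closed set whose closed points are those with $\mld(x)\le a+d$. By \ref{s-results}(c),
$$
T_i\subseteq L_i,\qquad \dim(L_i\cap E_i^-)\le d,\qquad \dim(L_{i+1}\cap E_i^+)<d.
$$
Let $L_i'$ be the part of $L_i$ over the intersection of $b$ very general hyperplane sections of $Z$, and put $e=d-b$. Then $\dim(L'_{i+1}\cap E_i^+)<e$ for all $i$. For infinitely many $i$, the set $L_i'\cap E_i^-$ contains a complete subvariety of dimension $e$. In rational homology we have maps
$$
H_{2e}(L_i')\to H_{2e}(L_i',L_i'\cap E_i^-)\simeq H_{2e}(L_{i+1}',L_{i+1}'\cap E_i^+)\simeq H_{2e}(L_{i+1}').
$$
The middle isomorphism holds because both spaces are proper over $Z_i$ and agree outside $E_i^\pm$. The last one holds for dimension reasons.

Every complete $e$-dimensional subvariety of $L'_{i+1}$ is the birational transform of one in $L_i'$. So the composite maps the span of the classes of such subvarieties of $L_i'$ onto the corresponding span for $L_{i+1}'$. It kills those contained in $E_i^-$, and their classes are nonzero since they have positive degree. The dimensions of these spans thus never increase and drop infinitely often, which is absurd.

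\medskip
\emph{Step 2.}
We turn to Theorem \ref{t-vol}. By \ref{s-results}(a) only its first assertion needs proof. If it fails, there are pairs $(Y_i/Z,B_{Y_i})$ below $(X/Z,B)$, closed points $y_i\in Y_i$, and germs $(R_i,v_i)$ in $K=\C(X)$ with
$$
R_i=\mathcal O_{Y_i,y_i},\qquad a(v_i,Y_i,0)=1,\qquad \vol(R_i,v_i)\to0.
$$
Let $V$ be a smooth compactification of a log resolution of $(X,B)$. Each $v_i$ has a centre on $Z$, hence on $X$, and
$$
\|v_i\|\le C\,a(v_i,X,B)\le C\,a(v_i,Y_i,B_{Y_i})\le C.
$$
Every divisor on $\Spec R_i$ is a divisor on $X$. So the divisors not on $X$ form a negligible set, and the sequence is controlled.

Let $\mathcal D$ be the vector space of $\Q$-divisors $G$ on $X$ such that $v_i(G_{Y_i})$ is bounded, where $G_{Y_i}$ is the pushforward. The components of an effective member of $\mathcal D$ belong to $\mathcal D$ and are negligible. By Lemma \ref{l-norm}(1), $\mathcal D$ contains principal divisors and pullbacks of Cartier divisors on $Z$. It contains each $B^j$, since $0\le v_i(B_{Y_i})<a(v_i,Y_i,0)=1$. It contains $K_X$, since with compatible canonical divisors
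$$
v_i(K_{Y_i})+a(v_i,Y_i,0)=v_i(K_V)+\|v_i\|.
$$
Hence $\mathcal D$ contains all admissible divisors. By (i) it contains $\pi_*\Gamma$, so it contains $\pi_*G$ for every $G\sim_\Q K_W+\Gamma/Z$. In particular, when such a $G$ is effective, all its components are negligible.

Let $k$ be the algebraic closure in $K$ of the field generated by $\C(Z)$ and the ratios of sections of multiples of $K_W+\Gamma$ on the generic fibre over $Z$. By the above and Lemma \ref{l-tame}, every element of $k$ is tame. If $k=K$, go to Step 6.

\medskip
\emph{Step 3.}
Replace $W$ by a log resolution on which the Iitaka fibration over $Z$ is a morphism, and $\Gamma$ by the positive part of its crepant pullback. This preserves (i) and (ii). The base of the fibration has function field $k$. The geometric generic fibre $(W_{\bar k},\Gamma_{\bar k})$ is a klt pair of Kodaira dimension zero over $\bar k$, a field abstractly isomorphic to $\C$. By (ii), the general fibres of its Albanese map have dimension $\le2$.

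By \ref{s-results}(d) this pair has a good log minimal model, whose log canonical divisor is torsion. If $0\le G\sim_\Q K_W+\Gamma/Z$, every divisor contracted on the way to this model is a component of $G_{\bar k}$. By repeated use of the second part of \ref{s-results}(d), the model has a finite \'etale cover
$$
(F,\Delta)=A\times(F_0,\Delta_0),
$$
where $A$ is an abelian variety, $(F_0,\Delta_0)$ is klt, $K_{F_0}+\Delta_0\sim_\Q0$, $\dim F_0\le2$ and $H^1(\mathcal O_{F_0})=0$. Either factor may be a point.

Replace $k$ by a finite extension over which all this is defined and Claim \ref{cl-cone} below holds. Replace $K$ by $k(F)$, and lift the germs by Lemma \ref{l-tame}(3). The new sequence is controlled, its volumes tend to zero, and $k$ is tame. A horizontal divisor that is not on $F$ lies over a divisor not on $W$, or over a component of $G$. So the horizontal divisors not on $F$ form a negligible set.

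Embed $Y_i$ in a projective space and choose a hyperplane that misses $y_i$. Pull it back to a sufficiently high projective model of $K$, restrict to the generic fibre over $k$, and push forward to $F$. We obtain a big effective divisor $\Sigma_i$ on $F$ whose linear system has no fixed component. No component of $\Sigma_i$ is a divisor on $\Spec R_i$, because its centre on the closure of $Y_i$ lies in the hyperplane.

\medskip
\emph{Step 4.}
By Claim \ref{cl-cone} there are finitely many effective base point free Cartier divisors $N_j$ on $F$ such that some $g_i\in\Aut_k(F,\Delta)$ moves $\Sigma_i$ into the cone they span modulo $\Q$-linear equivalence.

Let $V$ and $\mathcal G$ be as in Claim \ref{cl-aut}. The complement of $\mathcal G$ consists of divisors not on $V$, horizontal divisors not on $F$, and finitely many vertical divisors. It is therefore negligible.

Now transport $R_i$, $v_i$ and $\Sigma_i$ by $g_i$. Volumes and sizes are unchanged. The $g_i$ fix $k$ pointwise, preserve $\mathcal G$, and change norms by a factor bounded independently of $i$. So the new sequence is again controlled, $k$ is tame, and the complement of $\mathcal G$ is negligible. After replacing $\Sigma_i$ by a multiple, we have in addition functions $\sigma_i\in K^*$ and integers $c_{ij}\ge0$ with
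$$
\dv(\sigma_i)=\Sigma_i-\sum_jc_{ij}N_j\quad\text{on }F.
$$

\medskip
\emph{Step 5.}
We show that, after passing to a subsequence, every element of $K$ is tame. Let $J$ be the set of $j$ such that all components of $N_j$ are negligible. Pass to a subsequence such that no further subsequence enlarges $J$. Let $F\to T$ be the contraction over $k$ defined by $N_J=\sum_{j\in J}N_j$, and put $k_1=k(T)$. This field is generated over $k$ by the spaces $H^0(F,mN_J)\subset K$. So it is tame by Lemma \ref{l-tame}.

Suppose that $k_1\ne K$, and let $F_1$ be the generic fibre of $F\to T$. The $N_j$ with $j\in J$ are disjoint from $F_1$. Since $\Sigma_i$ is big, $c_i:=\max_{j\notin J}c_{ij}$ is positive. We may assume that $c_i=c_{ij_0}$ for a fixed $j_0\notin J$. Then
$$
\sigma_i\in H^0\Big(F_1,\ c_i\sum_{j\notin J}N_j|_{F_1}\Big).
$$
Note that the $c_{ij}$ with $j\in J$, which may be much larger than $c_i$, have disappeared. Apply Claim \ref{cl-content} to $K/k_1$, $\sigma_i$ and $v_i$. We get $h_i=u_i/\sigma_i^e$, with $u_i\in k_1^*$ and $v_i(h_i)\le Cc_i$.

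Let $\mathcal B$ be the union of the complement of $\mathcal G$, the finite set $\mathcal E$ in that claim, and the set of components of $N_{j_0}$ that are vertical over $k_1$. By Lemma \ref{l-tame}(2), $\mathcal B$ is negligible. Let $P$ be a divisor on $\Spec R_i$. There are three cases.
\begin{itemize}
\item If $P\in\mathcal B$, then $\ord_Ph_i\ge-Cc_i\|P\|$.
\item If $P\notin\mathcal B$ is vertical over $k_1$, then $\ord_Ph_i\ge0$, and $P$ is not a component of $N_{j_0}$.
\item If $P\notin\mathcal B$ is horizontal over $k_1$, then it is a divisor on $F$ and is not a component of $\Sigma_i$. So $\ord_Ph_i=e\sum_jc_{ij}\ord_PN_j\ge c_i\ord_PN_{j_0}$.
\end{itemize}
Let $G_i$ be the sum of those components of $N_{j_0}$ that appear on $\Spec R_i$. The three cases give
$$
c_iG_i\le\dv(h_i)+(C+1)\,c_i\,\Xi_i(\mathcal B).
$$
Dividing by $c_i$, we see that $s(G_i)$ is bounded. So the components of $N_{j_0}$ are negligible, contrary to the choice of $J$. Hence $k_1=K$.

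\medskip
\emph{Step 6.}
Now all of $K$ is tame. Fix a transcendence basis $z_1,\dots,z_n$ of $K$ over $\C$. There are $f_i\in R_i$ and integers $m_i\ge1$ such that $v_i(f_i)\le Cm_i$ and $\dv(f_i)$ is at least $m_i$ times the sum of the polar divisors of the $z_j$ on $\Spec R_i$. Let $l\ge1$, and let $p\in\C[z]$ be nonzero of degree $\le lm_i$. Then $f_i^lp\in R_i$, and $v_i(f_i^lp)\le C_0lm_i$ by Lemma \ref{l-norm}(4), with $C_0$ independent of $i$, $l$ and $p$. Therefore
$$
\dim_\C R_i/\{v_i>C_0lm_i\}\ge(lm_i)^n/n!.
$$
Letting $l\to\infty$ gives $\vol(R_i,v_i)\ge C_0^{-n}$ for all $i$, a contradiction.

\medskip
It remains to state and prove the three claims.

\begin{claim}\label{cl-cone}
Let $(F,\Delta)=A\times(F_0,\Delta_0)$ be as in Step 3. After a finite extension of $k$, there are finitely many effective base point free Cartier divisors $N_j$ on $F$ with the following property. For every big effective divisor $\Sigma$ on $F$ whose linear system has no fixed component, there are $g\in\Aut_k(F,\Delta)$ and rational numbers $c_j\ge0$ with $g^*\Sigma\sim_\Q\sum c_jN_j$.
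\end{claim}

\begin{proof}
The variety $F_0$ is geometrically $\Q$-factorial and its resolutions have irregularity zero. So over $\bar k$ the class of $\Sigma$ is a sum of pullbacks of $\Q$-Cartier classes from the two factors. By the K\"unneth formula both are big and have no fixed component. Hence both are nef.

Apply \ref{s-results}(e) to each factor. The two fundamental domains are spanned by finitely many effective nef divisors. These are semi-ample, on $F_0$ by log abundance in dimension $\le 2$. Let the $N_j'$ be base point free multiples of their pullbacks. Extend $k$ so that the $N_j'$ are defined over it, together with finitely many automorphisms generating the two actions on $N^1$. After applying a $k$-automorphism we then have $\Sigma\equiv D:=\sum c_jN_j'$ with rational $c_j\ge 0$.

Let $\tau_Q$ denote translation by $Q\in A(k)$. The map $\phi(Q)=\tau_Q^*D-D$ is additive and depends only on the numerical class of $D$. It induces an isomorphism $A(k)\otimes\Q\to\mathrm{Pic}^0(F)(k)\otimes\Q$, because $D$ is ample on $A$. So $\Sigma\sim_\Q D+\phi(Q)$ for some $Q\in A(k)\otimes\Q$. Translating $\Sigma$ changes $Q$ by an arbitrary element of $A(k)$.

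By the Lang--N\'eron theorem, $A(k)$ is finitely generated modulo a divisible subgroup. Hence there are finitely many $Q_l\in A(k)$ whose rational convex hull meets every coset of the image of $A(k)$ in $A(k)\otimes\Q$. We may thus assume that $Q=\sum t_lQ_l$, with $t_l\ge0$ and $\sum t_l=1$. Then $\Sigma\sim_\Q\sum_{j,l}c_jt_l\,\tau_{Q_l}^*N_j'$, so the divisors $\tau_{Q_l}^*N_j'$ have the required property.
\end{proof}

\begin{claim}\label{cl-aut}
There is $C$ such that $\|gv\|\le C\|v\|$ for all valuations $v$ of $K=k(F)$ and all $g\in\Aut_k(F,\Delta)$. Moreover, on a suitable smooth projective model $V$ of $K$, which may be taken to dominate any given one, there is an $\Aut_k(F,\Delta)$-invariant set $\mathcal G$ of prime divisors with these properties: it contains all but finitely many prime divisors on $V$, and its horizontal members are exactly the prime divisors on $F$.
\end{claim}

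\begin{proof}
Let $S$ be a smooth projective model of $k$. Take a rational $m$-canonical form on $F/k$ with divisor $-m\Delta$, and multiply it by a nonzero rational $m$-canonical form on $S$. This gives an $m$-canonical form $\omega$ of $K$ with $g^*\omega=\chi(g)\omega$, where $\chi(g)\in k^*$. Choose $f\colon V\to S$ such that the generic fibre maps to $F$ and $\Theta=-\frac1m\dv(\omega)$ has simple normal crossing support. The horizontal coefficients of $\Theta$ are less than $1$.

For a prime divisor $Q$ on $S$, consider the infimum of $a(v,V,\Theta)$ over all $v$ with $v|_k=\ord_Q$. It is the log canonical threshold of $f^*Q$ over the generic point of $Q$, so it is finite. The automorphism $g$ permutes these $v$ and shifts all their log discrepancies by the same number $\pm\frac1m\ord_Q\chi(g)$. Thus $\ord_Q\chi(g)=0$ for all $Q$. So $\chi(g)$ is constant and $a(\cdot,V,\Theta)$ is invariant.

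Choose an effective divisor $H$ on $S$ such that $(V,\Theta-f^*H)$ is sub-klt. Its log discrepancy function is also invariant, and Lemma \ref{l-norm}(2) gives the first assertion.

For all but finitely many $Q$, the following holds over the generic point of $Q$: $\Theta$ is horizontal, $f^*Q$ is a prime divisor $P_Q$, and $\Theta+P_Q$ has simple normal crossing support. Then $\ord_{P_Q}$ is the only valuation attaining the above infimum, so it is fixed by every $g$. Let $\mathcal G$ consist of these $P_Q$ and the prime divisors on $F$.
\end{proof}

The last claim is a version of Izumi's inequality which is uniform over the base. It makes no use of the Calabi--Yau condition.

\begin{claim}\label{cl-content}
Let $k\subsetneq K$ be finitely generated fields over $\C$, with $k$ algebraically closed in $K$. Let $V$ be a smooth projective model of $K/\C$, let $F$ be a normal projective model of $K/k$, and let $N\ge0$ be a divisor on $F$. There are an integer $e\ge1$, a constant $C$, and a finite set $\mathcal E$ of vertical divisors on $V$ with the following property. For every integer $c\ge1$, every nonzero $\sigma\in H^0(F,cN)$ and every valuation $v$, there is $u\in k^*$ such that $h=u/\sigma^e$ satisfies:
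\begin{enumerate}
\item $v(h)\le Cc\|v\|$;
\item $w(h)\ge-Cc\|w\|$ for every valuation $w$;
\item $\ord_Ph\ge0$ for every vertical divisor $P\notin\mathcal E$ on $V$.
\end{enumerate}
\end{claim}

\begin{proof}
Assume first that $F$ has a smooth $k$-point. We prove the claim in this case with $e=1$.

Let $t_1,\dots,t_d$ be regular parameters at the point, and put $y_j=t_j/t_1$ for $j\ge2$. The exceptional divisor of the blow-up of the point is a rational point of the smooth projective curve over $k(y_2,\dots,y_d)$ with function field $K$. By Riemann--Roch, it is the only zero of some function $y_1$ on this curve. So the extension $K/k(y)$, of degree $\ell$ say, is totally ramified along $y_1=0$. Take a uniformiser and multiply it by a suitable polynomial prime to $y_1$. We obtain $K=k(y)(\theta)$ with
$$
\theta^\ell+b_1\theta^{\ell-1}+\dots+b_\ell=0,\qquad b_j\in y_1k[y],\qquad b_\ell\notin y_1^2k[y].
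$$

Enlarging $N$, we may assume that its section ring is generated in degree one. Choose $0\ne q\in k[y]$ with $qH^0(F,N)\subseteq k[y,\theta]$. Then
$$
\tau:=q^c\sigma=\sum_{j=0}^{\ell-1}\tau_j\theta^j,\qquad\tau_j\in k[y],\quad\deg\tau_j\le Cc.
$$
For the degree bound, give $\theta$ a weight so large that using its equation does not increase the weighted degree. For a valuation $w$ put $\gamma_w=\min_j\gamma_w(\tau_j)$, and write $O$ for any quantity of absolute value at most $Cc\|w\|$. We will show that
\begin{equation}\tag{$*$}
w(\sigma)=\gamma_w+O.
\end{equation}
By Lemma \ref{l-norm}, $w(\sigma)=w(\tau)+O$ and $w(\tau)\ge\gamma_w+O$.

For the reverse inequality we estimate the norm $\Nm\tau\in k[y]$, which has degree $\le Cc$. Let $C_1$ be a large constant, and choose $t\in[C_1\|w\|,2C_1\|w\|]$ outside $\Q\cdot w(k^*)$. Define an auxiliary real valuation of $k(y)$ by
$$
w_t\Big(\sum u_\mu y^\mu\Big)=\min_\mu\big(w(u_\mu)+\mu_1t\big).
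$$
If $C_1$ is large enough, independently of $w$, then $w_t(b_\ell)=t+\beta$ with $\beta\in w(k^*)$ and $|\beta|\le C\|w\|$, while $w_t(b_j)>j(t+\beta)/\ell$ for $j<\ell$. Extend $w_t$ to a Galois closure of $K/k(y)$. By the Newton polygon, every conjugate of $\theta$ has value $(t+\beta)/\ell$. This number has order $\ell$ modulo $w_t(k(y)^*)=w(k^*)+\mathbb Zt$. So in each conjugate of $\sum\tau_j\theta^j$ the nonzero terms have distinct values, and the conjugate has value $\gamma_w+O$. By Lemma \ref{l-norm}(4),
$$
w(\Nm\tau)=\gamma_w(\Nm\tau)+O\le w_t(\Nm\tau)+O=\ell\gamma_w+O.
$$
On the other hand, $\Nm(\tau)/\tau$ is a fixed form of degree $\ell-1$, with coefficients in $K$, evaluated at the $\tau_j$. So $w(\Nm(\tau)/\tau)\ge(\ell-1)\gamma_w+O$. Subtracting proves $(*)$.

Next, spread out the equation of $\theta$ to a hypersurface in $S\times\mathbb A^{d+1}$, where $S$ is a smooth affine model of $k$. Shrink $S$ so that all fibres are geometrically integral and $q$ does not vanish identically on any of them. The hypersurface is birational to $V$. So all but finitely many vertical divisors $P$ on $V$ are full preimages in it of prime divisors on $S$. The monomials $y^\mu\theta^j$ with $j<\ell$ remain linearly independent on every fibre. Hence for these $P$ we have exactly $\ord_P\sigma=\gamma_{\ord_P}$.

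Let $u$ be a general $\C$-linear combination of the coefficients of the $\tau_j$. Then $w(u)\ge\gamma_w$ for all $w$, with equality for $w=v$. So $u/\sigma$ satisfies (1)--(3). Clearly $u$ can be chosen so that (1) holds for finitely many given valuations at once.

In general, choose a Galois extension $k'/k$ over which $F$ has a smooth point, and let $e$ be its degree. Apply the above to $K'=K\otimes_kk'$ and to all extensions of $v$, obtaining $u'\in k'$. Put $u=\Nm_{k'/k}u'$, so that $h=\Nm_{K'/K}(u'/\sigma)$. Then $w(h)$ is a sum of $e$ terms $w'(u'/\sigma)$, where each $w'$ extends $w$. So (1) and (2) follow from Lemma \ref{l-norm}(3). Property (3) follows by using a model of $K'$ that maps to $V$.
\end{proof}

This completes the proofs of Theorems \ref{t-main} and \ref{t-vol}.

\section{Some remarks}

Extremality of the flips was never used. A sequence of flips, together with the data in Theorem \ref{t-main}, is defined over a countable field, which embeds in $\C$. So Theorem \ref{t-main} and Corollary \ref{c-main} hold over every algebraically closed field of characteristic zero.

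In the big case only finitely many marked models occur in the LMMP \cite{H}. This fails in our setting. Let $X$ be the product of a smooth variety with big anticanonical divisor and a rational elliptic surface with infinitely many sections. Then $\kappa(-K_X)=n-1$, the divisor $K_X$ is not pseudo-effective, and the LMMP has infinitely many possible first steps. The automorphisms in Step 4 take the place of finiteness.

We have not proved the full termination conjecture, nor its pseudo-effective case. Condition (ii) enters only through the description of the fibre in Step 3 and through Claim \ref{cl-cone}. To reach Kodaira dimension $n-3$ in all cases by this method, one would need an analogue of that claim for the movable cones of Calabi--Yau threefolds. Uniruled surfaces are excluded from Corollary \ref{c-main}(3) for a different reason: such a surface may have a non-polyhedral nef cone and no nontrivial automorphism, in which case the analogue of Claim \ref{cl-cone} is false.

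\begin{thebibliography}{BCHM}

\bibitem[A1]{A1} F.~Ambro, \emph{On minimal log discrepancies}, Math. Res. Lett. 6 (1999).

\bibitem[A2]{A2} F.~Ambro, \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. 141 (2005).

\bibitem[B]{B} C.~Birkar, \emph{On termination of log flips in dimension four}, Math. Ann. 346 (2010).

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~M\textsuperscript{c}Kernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BC]{BC} C.~Birkar, J.~A.~Chen, \emph{Varieties fibred over abelian varieties with fibres of log general type}, Adv. Math. 270 (2015).

\bibitem[CT]{CT} G.~Chen, N.~Tsakanikas, \emph{On the termination of flips for log canonical generalized pairs}, Acta Math. Sin. (Engl. Ser.) 39 (2023).

\bibitem[HQZ]{HQZ} J.~Han, L.~Qi, Z.~Zhuang, \emph{Boundedness in general type MMP}, arXiv:2506.20183.

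\bibitem[H]{H} K.~Hashizume, \emph{Full termination of MMP for klt pairs with big boundaries}, arXiv:2609.33679.

\bibitem[K]{K} Y.~Kawamata, \emph{On the cone of divisors of Calabi--Yau fiber spaces}, Internat. J. Math. 8 (1997).

\bibitem[KM]{KM} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[La]{La} A.~Landi, \emph{Minimal log discrepancies are lower semicontinuous and bounded}, arXiv:2611.30971.

\bibitem[LX]{LX} C.~Li, C.~Xu, \emph{Stability of valuations and Koll\'ar components}, J. Eur. Math. Soc. 22 (2020).

\bibitem[Lo]{Lo} E.~Looijenga, \emph{Discrete automorphism groups of convex cones of finite type}, Compos. Math. 150 (2014).

\bibitem[M]{M} J.~Moraga, \emph{Termination of pseudo-effective $4$-fold flips}, arXiv:1802.10202.

\bibitem[N]{N} Y.~Nakamura, \emph{On semi-continuity problems for minimal log discrepancies}, J. Reine Angew. Math. 711 (2016).

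\bibitem[O]{O} OpenAI, \emph{Termination for projective log canonical fourfolds with rational boundary}, preprint (2026), github.com/openai/math.

\bibitem[PS]{PS} A.~Prendergast-Smith, \emph{The cone conjecture for abelian varieties}, J. Math. Sci. Univ. Tokyo 19 (2012).

\bibitem[Sh]{Sh} V.~V.~Shokurov, \emph{Letters of a bi-rationalist V. Minimal log discrepancies and termination of log flips}, Proc. Steklov Inst. Math. 246 (2004).

\bibitem[T]{T} B.~Totaro, \emph{The cone conjecture for Calabi--Yau pairs in dimension $2$}, Duke Math. J. 154 (2010).

\bibitem[Tr]{Tr} P.~Q.~B.~Tran, \emph{Termination of flips for uniruled generalized log canonical pairs with positive dimensional maximal rationally connected fibration}, arXiv:2612.30994.

\bibitem[XZ]{XZ} C.~Xu, Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).

\end{thebibliography}

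\end{document}
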